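\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{obs}[teo]{Remark}
\newtheorem{question}{Question}

\begin{document}

\title[Generators without hyperinvariant subspaces]
{Quasinilpotent generators of the hyperfinite $\mathrm{II}_1$ factor without hyperinvariant subspaces}
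\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tucci associated a quinpotent-free tensor formula $A=\sum_j c_jV_j$ to every summable sequence $\{c_j\}_j$, obtaining quasinilpotent operators in the hyperfinite $\mathrm{II}_1$-factor $\cR$. He asked whether the generators given by $c_j=\alpha^j$ have non-trivial hyperinvariant subspaces. We prove that they have none, for every $0<\alpha<1$. The same holds for all sequences that decay regularly at a stretched exponential rate or faster. More precisely, no non-trivial projection of $\cR$ is invariant under all the finite matrices that commute with $A$. This yields an increasing sequence of finite dimensional operator algebras whose union is transitive and not weakly dense.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ belong to a von Neumann algebra $\cM\subseteq\mathcal B(\cH)$. A projection $p$ is invariant for $T$ if $(1-p)Tp=0$. A closed subspace is hyperinvariant for $T$ if every bounded operator commuting with $T$ maps it into itself. The unitaries of $\cM'$ commute with $T$, so the projection onto a hyperinvariant subspace lies in $\cM$ (see \cite{Dyk}).

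When $\cM$ is a $\mathrm{II}_1$-factor, Haagerup and Schultz \cite{HS} found non-trivial hyperinvariant subspaces for every operator whose Brown measure is not a point mass. Their theorem leaves out the quasinilpotent operators. Some of these have hyperinvariant subspaces all the same, as Dykema and Haagerup \cite{DH} showed for the quasinilpotent DT-operator.

In \cite{Tuc}, Tucci studied the following elements of the hyperfinite factor $\cR=\overline{\bigotimes}_{j\geq1}M_2(\C)$:
\begin{equation}\label{defA}
A=\sum_{j=1}^{\infty}c_jV_j,\qquad V_j=I^{\otimes(j-1)}\otimes\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad \{c_j\}_j\in l_1(\N).
\end{equation}
He proved that $A$ is quasinilpotent, that it has non-trivial invariant projections in $\cR$, and that it generates $\cR$ when the $|c_j|$ are distinct and non-zero. He then excluded two kinds of non-trivial hyperinvariant subspaces: those whose projection lies in a finite tensor product and, for $c_j=\alpha^j$, those defined by the decay of $\norm{A^m\xi}$. He left open whether $\sum_j\alpha^jV_j$ has any non-trivial hyperinvariant subspace \cite[Question 1]{Tuc}.

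The general hyperinvariant subspace problem was answered negatively in 2026 by OpenAI, with two constructions. The first \cite{O2}, simplified by M\"uller and Tomilov \cite{MT}, is a direct integral of weighted shifts whose invariant subspaces are described by a theorem of Domar \cite{Dom}. The second \cite{O1} is a weighted irrational rotation, with an inductively constructed weight, that has no non-trivial invariant projection in $\cR$. Later preprints give operators without invariant subspaces \cite{Cla,Bad} and generators without invariant projections in infinite hyperfinite factors \cite{Cha}. All these operators were built for the purpose, and as far as we know Tucci's question has remained open. Since $A$ has invariant projections of every trace (Remark \ref{nest}), a negative answer has to exploit the commutant of $A$ inside $\cR$.

In this paper we answer the question. We say that $\{c_j\}_j$ \emph{decays regularly} if there are $\varepsilon,M>0$ and positive numbers $\gamma_j$ such that
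\begin{equation}\label{reg}
\frac{\gamma_j}{j^{\varepsilon}}\ \text{ is non-decreasing}\quad\text{and}\quad (j+1)^{-M}\leq |c_j|\,e^{\gamma_j}\leq (j+1)^M .
\end{equation}
Examples are $\alpha^j$ for $0<\alpha<1$, $\exp(-j^s)$ for $s>0$, and $1/j!$.

\begin{teo}\label{main}
Assume that $\{c_j\}_j$ decays regularly, and let $\cC$ be the algebra of all the elements of $\bigcup_L M_2(\C)^{\otimes L}$ that commute with $A$. The only projections of $\cR$ invariant under $\cC$ are $0$ and $1$. In particular, $A$ has no non-trivial hyperinvariant subspace in any normal unital representation of $\cR$.
\end{teo}

The outline of the proof has a close precedent in \cite{O1}. There, an invariant projection and its complement are tested at two points drawn from an ordered coupling, and the contradiction comes from a product of two polynomials that cannot be small. The selection of a dominant term by a weighted maximum is in the spirit of \cite{Dom}. Both of those papers deal with scalar weighted shifts. Our main task is to construct the commuting operators that make such a scheme work for \eqref{defA}, where the coefficients are given in advance. We obtain them from the representation theory of $\mathfrak{sl}_2$. No result of the recent preprints is used in the proofs.

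In section \S3 we correct a rank one operator so that it is annihilated by an iterated commutator of controlled order. In section \S4 we turn it into an element of $\cC$, with estimates that do not depend on the number of tensor factors. Section \S5 contains the coupling. In section \S6 we prove Theorem \ref{main} and give an application to transitive algebras. We do not settle the problem for every summable sequence. We do show that, whenever all the $c_j$ are non-zero, the diagonal masa contains no non-trivial hyperinvariant projection.

\section{Notation and Preliminaries}

\subsection{Finite tensor products}
Let $\tau$ be the trace of $\cR$, and put $P_j=V_jV_j^*$ and $Q_j=V_j^*V_j$. We write
$$\cM_L=M_2(\C)^{\otimes L},\qquad A_L=\sum_{j\leq L}c_jV_j,\qquad \cC_L=\{S\in\cM_L: SA_L=A_LS\}.$$
Since $\cM_L$ commutes with $V_j$ for $j>L$, the algebras $\cC_L$ increase and their union is $\cC$.

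For a finite set $I\subset\N$ let $\cH_I=(\C^2)^{\otimes I}$. Its standard orthonormal basis $\{e_x\}$ is indexed by the words $x\in\{1,-1\}^I$, with $(P_j-Q_j)e_x=x_je_x$. The space $\Omega=\{1,-1\}^{\N}$ carries the uniform product measure $\mathbf m$. Inner products are linear in the first variable. We denote by $\chi^*$ the functional $\ip{\cdot}{\chi}$, and by $\Pi_{\cX}$ the orthogonal projection onto a subspace $\cX$.

\subsection{Representations of $\mathfrak{sl}_2$}
A \emph{triple} on a finite dimensional complex space consists of operators $(E,F,H)$ with $[E,F]=H$, $[H,E]=2E$ and $[H,F]=-2F$. The eigenvalues of $H$ are called weights. We use the following standard facts \cite[\S\S6--7]{Hum}. The space is a direct sum of irreducible modules. The irreducible module of highest weight $m\in\{0,1,2,\dots\}$ has a basis $v,Fv,\dots,F^mv$, of weights $m,m-2,\dots,-m$, with $Ev=0$. Whenever $Ev=0$ and $Hv=mv$,
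\begin{equation}\label{sl2}
EF^lv=l(m-l+1)F^{l-1}v\qquad(l\geq1).
\end{equation}

From now on all the $c_j$ are non-zero. On $\cH_I$ we have the triple
$$E_I=\sum_{j\in I}c_jV_j,\qquad F_I=\sum_{j\in I}c_j^{-1}V_j^*,\qquad H_I=\sum_{j\in I}(P_j-Q_j).$$
The vector $e_x$ has weight $h_I(x)=\sum_{j\in I}x_j$. The weight spaces are mutually orthogonal, but the irreducible summands need not be.

The operators $(E_I^*,F_I^*,-H_I)$ form the \emph{adjoint triple}. It is obtained from the triple of $\{\overline{c_j}\}_j$ by the unitary $e_x\mapsto e_{-x}$, so each statement below has an adjoint version. Let $\cY_I(J)$ be the sum of the irreducible submodules of highest weight at most $J$ for $(E_I,F_I,H_I)$. Let $\cX_I(J)$ be the corresponding space for the adjoint triple.

\begin{lem}\label{dim}
Let $|I|=\ell$ and let $y\in\{1,-1\}^I$ be uniformly distributed.
\begin{enumerate}
\item $\mathbb E\,\dist(e_y,\cY_I(J))^2\leq 4\exp(-J^2/(8\ell))$.
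\item For every weight $h\geq0$ and every $n\geq1$,
$$\mathbb E\big[\dist(e_y,\ker E_I^{\,n})^2\ \big|\ h_I(y)=h\big]\leq \exp(-hn/\ell).$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) The expectation is $2^{-\ell}$ times the codimension of $\cY_I(J)$. In an irreducible module of highest weight $m>J$, at least half of the weights have modulus at least $m/2$. So the expectation is at most $2\,\mathbb P(|h_I(y)|\geq J/2)$, and Hoeffding's inequality applies.

(2) Let $N_h$ be the dimension of the space of weight $h$. The kernel is invariant under the selfadjoint operator $H_I$. Hence the conditional expectation is the rank of $E_I^{\,n}$ on this weight space divided by $N_h$, which is at most $N_{h+2n}/N_h$. For every weight $h'\geq h$ we have $N_{h'+2}/N_{h'}=(\ell-h')/(\ell+h'+2)\leq 1-h/\ell$.
\end{proof}

\begin{lem}\label{chain}
Let $(E,F,H)$ be a triple on a finite dimensional Hilbert space, with $\norm E\leq\frac12$ and $\norm F\leq\omega^{-1}$, where $0<\omega\leq1$. Let $n\leq d$ be positive integers. Let $\mu$ be a vector of weight $h\geq d$ with $\norm\mu\leq1$ and $E^{n+1}\mu=0$. Then $\omega^n\mu=w_0+\dots+w_n$, where each $w_i$ is the term $\mu_i$ of some sequence $\mu_0,\dots,\mu_d$ such that
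\begin{equation}\label{eqchain}
E\mu_0=0,\qquad E\mu_j=\mu_{j-1}\quad(j\geq1),\qquad \norm{\mu_j}\leq\omega^{-j}.
\end{equation}
\end{lem}

\begin{proof}
Let $w_i$ be the isotypic component of $\omega^n\mu$ of highest weight $h+2i$. By \eqref{sl2}, $w_i=0$ for $i>n$, and $FEw_i=\theta_iw_i$, where the $\theta_i=i(h+i+1)$ are distinct integers. Therefore
$$w_i=\prod_{l\neq i,\ w_l\neq0}\frac{FE-\theta_l}{\theta_i-\theta_l}\ \omega^n\mu\qquad(0\leq i\leq n).$$
There are at most $n$ factors. Each has norm at most $2\norm{FE}\leq\omega^{-1}$, because $\theta_l$ is an eigenvalue of $FE$. Thus $\norm{w_i}\leq1$. The vector $v=E^iw_i$ has weight $h+2i$, and it satisfies $Ev=0$ and $\norm v\leq1$. By \eqref{sl2}, the vectors
$$\mu_j=\frac{F^jv}{\prod_{l=1}^j l(h+2i-l+1)}\qquad(0\leq j\leq d)$$
satisfy \eqref{eqchain}, and $\mu_i=w_i$.
\end{proof}

\section{Iterated Commutators}

This section and the next one are finite dimensional and share the following setting. We fix a partition of $\{1,\dots,L\}$ into blocks $I_0,I_1,\dots,I_k$ with $k\geq2$, positive integers $J_1,\dots,J_k$, and a number $0<\omega\leq\frac1{24}$. We abbreviate $E_{I_b}$ to $E_b$, and similarly for $F_b$ and $H_b$. We write $a\prec b$ if $1\leq a<b$ and $b-a$ is even. We assume that
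\begin{equation}\label{standing}
\begin{gathered}
\norm{E_0},\norm{E_1}\leq\tfrac12,\qquad \norm{F_0}\leq\omega^{-1},\\
\sum_{b\geq2}\norm{E_b}\leq\omega^5,\qquad \sum_{b}\sum_{a\prec b}\norm{F_a}\,\norm{E_b}\leq\omega^3.
\end{gathered}
\end{equation}
Adjacent blocks never meet in the last sum. This is why the odd and the even blocks will be treated separately.

Let $\cH'=\bigotimes_{b\geq1}\cH_{I_b}$ and $B=E_1+\dots+E_k$, so that $A_L=E_0\otimes1+1\otimes B$ on $\cH_{I_0}\otimes\cH'$. For an operator $K$ on $\cH'$ put $\Delta K=BK-KB$. Define
$$\cY=\bigotimes_{b=1}^k\cY_{I_b}(J_b),\qquad \cX=\bigotimes_{b=1}^k\cX_{I_b}(J_b).$$
These spaces are the orthogonal sums of their joint eigenspaces $\cY_{\bh}$ and $\cX_{\bg}$ for $(H_1,\dots,H_k)$, where $\bh,\bg\in\Z^k$. Put $|\bh|=\frac12\sum_b|h_b|$, and let $\eta_{\bh}$ be the orthogonal projection of $\eta\in\cH'$ onto $\cY_{\bh}$. For $\nu\in\cY$ and $\eta\in\cH'$ define
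$$\norm{\nu}_{\bh}=\sum_{\bh'}\omega^{-|\bh'-\bh|}\norm{\nu_{\bh'}},\qquad [\eta]_{\bh}=\max_{\bh'}\ \omega^{|\bh'-\bh|}\norm{\eta_{\bh'}}.$$
Then $\norm\nu\leq\norm\nu_{\bh}$ and $|\ip\nu\eta|\leq\norm\nu_{\bh}[\eta]_{\bh}$. The operators $E_b$ and $F_b$ move a joint weight by distance one. Hence their norms on $(\cY,\norm\cdot_{\bh})$ are at most $\omega^{-1}\norm{E_b}$ and $\omega^{-1}\norm{F_b}$.

The notations $\xi_{\bg}$, $\norm\chi_{\bg}$ and $[\xi]_{\bg}$, with the letter $\bg$, refer in the same way to $\cX$. The same bounds hold there for $E_b^*$ and $F_b^*$. Finally, for an integer $r\geq0$, we call $(\bg,\bh)$ \emph{$r$-ordered} if
\begin{equation}\label{ordered}
r+\sum_{a\prec b}(h_a-g_a)\geq 2J_b\qquad(1\leq b\leq k).
\end{equation}

The next Lemma iterates the classical Clebsch--Gordan formula for a highest weight vector in a tensor product.

\begin{lem}\label{CG}
Let $(\se_i,\sff_i,\sh_i)$, $1\leq i\leq s$, be mutually commuting triples, and let $v$ be a vector with $\sh_iv=z_iv$, $z_i\in\Z$. Let $r\geq0$ be an integer and put $r_i=r+z_1+\dots+z_{i-1}$. Assume that $r_i\geq0$ and $\se_i^{\,r_i+1}=0$ for $1\leq i\leq s$. Define
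$$\Gamma_i=\sum_{l=0}^{r_i}a_{i,l}\,(\sff_1+\dots+\sff_{i-1})^l\,\se_i^{\,l},\qquad a_{i,l}=\frac{(-1)^l(r_i-l)!}{l!\;r_i!}.$$
Then $(\se_1+\dots+\se_s)^{r+1}\,\Gamma_s\cdots\Gamma_1v=0$.
\end{lem}

\begin{proof}
Tensor the space with the irreducible module $W$ of highest weight $r$. Call its triple $(\se_0,\sff_0,\sh_0)$ and its highest weight vector $w$. Define $\widetilde\Gamma_i$ in the same way as $\Gamma_i$, but with the sum $\sff_0+\dots+\sff_{i-1}$. Put $v_0=w\otimes v$ and $v_i=\widetilde\Gamma_iv_{i-1}$.

We claim that $v_i$ is annihilated by $\se_0+\dots+\se_i$, and has weight $r_{i+1}$ for $\sh_0+\dots+\sh_i$ and weight $z_j$ for $\sh_j$ when $j>i$. This is clear for $i=0$. Assume it for $i-1$, and write $\se=\se_0+\dots+\se_{i-1}$ and $\sff=\sff_0+\dots+\sff_{i-1}$. The claims about weights hold for $v_i$ because $\sff\se_i$ commutes with the operators concerned. Since $l(r_i-l+1)a_{i,l}=-a_{i,l-1}$, formula \eqref{sl2} gives
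$$(\se+\se_i)v_i=-\sum_{l=1}^{r_i}a_{i,l-1}\sff^{\,l-1}\se_i^{\,l}v_{i-1}+\sum_{l=0}^{r_i}a_{i,l}\sff^{\,l}\se_i^{\,l+1}v_{i-1}=0 .$$
This proves the claim. It follows that $(\se_1+\dots+\se_s)^{r+1}v_s=(-\se_0)^{r+1}v_s=0$. Now apply, in the factor $W$, the functional that equals $1$ at $w$ and vanishes on $\sff_0W$. It sends $v_s$ to $\Gamma_s\cdots\Gamma_1v$.
\end{proof}

\begin{prop}\label{tail}
Let $(\bg,\bh)$ be $R$-ordered and let $m\geq0$ be an integer. Suppose that $\xi,\eta$ lie in the unit ball of $\cH'$ and that $[\xi]_{\bg}[\eta]_{\bh}\geq\omega^m$. Put $r=R+2m$. Then there is an operator $K=\Pi_{\cY}K\Pi_{\cX}$ such that
$$\norm K\leq1,\qquad \Delta^{2r+1}K=0,\qquad |\ip{K\xi}{\eta}|\geq\tfrac12\,\omega^m .$$
\end{prop}

\begin{proof}
Let $\bg'$ and $\bh'$ attain the maxima that define $[\xi]_{\bg}$ and $[\eta]_{\bh}$, and put $\beta=\norm{\xi_{\bg'}}\norm{\eta_{\bh'}}$. The hypothesis gives $\beta\geq\omega^m$ and $|\bg'-\bg|+|\bh'-\bh|\leq m$. Hence $(\bg',\bh')$ is $r$-ordered. By maximality and the triangle inequality,
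$$[\xi]_{\bg'}=\norm{\xi_{\bg'}},\qquad [\eta]_{\bh'}=\norm{\eta_{\bh'}}.$$

Let $\mathcal K$ be the span of the operators $\nu\chi^*$ with $\nu\in\cY$ and $\chi\in\cX$. Give it the norm
$$\norm K_\pi=\inf\Big\{\sum_i\norm{\nu_i}_{\bh'}\norm{\chi_i}_{\bg'}\ :\ K=\sum_i\nu_i\chi_i^*\Big\}.$$
Then $\norm K\leq\norm K_\pi$ and $|\ip{K\xi}\eta|\leq\beta\norm K_\pi$. The operator $K_0=\beta^{-1}\eta_{\bh'}(\xi_{\bg'})^*$ satisfies $\norm{K_0}_\pi\leq1$ and $\ip{K_0\xi}\eta=\beta$.

The maps $\se_b=[E_b,\cdot\,]$, $\sff_b=[F_b,\cdot\,]$ and $\sh_b=[H_b,\cdot\,]$ form commuting triples on $\mathcal K$, and $\sh_bK_0=(h_b'-g_b')K_0$. From
$$\se_b(\nu\chi^*)=(E_b\nu)\chi^*-\nu(E_b^*\chi)^*$$
we see that $\se_b^{\,2J_b+1}=0$ and that $\se_b$ has norm at most $2\omega^{-1}\norm{E_b}$ on $(\mathcal K,\norm\cdot_\pi)$. Likewise $\sff_b$ has norm at most $2\omega^{-1}\norm{F_b}$.

Since $(\bg',\bh')$ is $r$-ordered, Lemma \ref{CG} applies to $K_0$ and the odd blocks. It also applies to $K_0$ and the even blocks. Let $\Gamma_{\rm odd}$ and $\Gamma_{\rm even}$ be the resulting products, and put $K_1=\Gamma_{\rm odd}\Gamma_{\rm even}K_0$. Maps attached to different parities commute. So $K_1$ is annihilated by the $(r+1)$-th powers of both $\sum_{b\ \rm odd}\se_b$ and $\sum_{b\ \rm even}\se_b$. The sum of these two maps is $\Delta$, and therefore $\Delta^{2r+1}K_1=0$.

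As $a_{i,0}=1$ and $|a_{i,l}|\leq1/l!$, expanding the products gives
$$\norm{K_1-K_0}_\pi\leq\exp\Big(4\omega^{-2}\sum_b\sum_{a\prec b}\norm{F_a}\norm{E_b}\Big)-1\leq \exp(4\omega)-1\leq\tfrac15 .$$
Thus $K=\frac56K_1$ has the required properties.
\end{proof}

\section{Operators Commuting with $A_L$}

We now use long Jordan chains in the block $I_0$ to pass from $\Delta^{2r+1}K=0$ to exact commutation. What matters in the following Proposition is that its lower bound depends neither on $k$ nor on $L$.

\begin{prop}\label{key}
In the setting of section \S3, put $J=J_1$. Let $1\leq n\leq J$ and $R\geq0$ be integers, put $d=2R+174J$, and let $\delta>0$. Assume that
\begin{equation}\label{small}
\omega^J\leq\min\{4^{-d},\ \delta/(n+1)\}.
\end{equation}
Let $\mu,\lambda\in\cH_{I_0}$, $\nu\in\cY_{\bh}$, $\chi\in\cX_{\bg}$ and $\xi,\eta\in\cH_{I_0}\otimes\cH'$ have norm at most one. Suppose that
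\begin{enumerate}
\item $\mu$ and $\lambda$ are eigenvectors of $H_0$, with eigenvalues at least $d$ and at most $-d$ respectively, and $E_0^{\,n+1}\mu=(E_0^*)^{n+1}\lambda=0$;
\item $(\bg,\bh)$ is $R$-ordered;
\item $|\ip{\xi}{\lambda\otimes\chi}|\geq\delta$ and $|\ip{\mu\otimes\nu}{\eta}|\geq\delta$.
\end{enumerate}
Then there is $S\in\cC_L$ with $\norm S\leq1$ and $|\ip{S\xi}\eta|\geq\omega^{36J}$.
\end{prop}

\begin{proof}
\emph{Step 1: two operator valued polynomials.} Put $\rho=\omega^3$. Give $\cY$ either the Hilbert norm or the norm $\norm\cdot_{\bh}$. On this space $E_1^{J+1}=0$, the operator $E_1$ has norm at most $\omega^{-1}$, and $B-E_1$ has norm at most $\omega^4$. By the binomial formula,
$$\norm{B^j|_{\cY}}\leq\omega^{-5J}(2\omega^4)^j\leq\omega^{-5J}(\rho/2)^j .$$
Expanding in powers of the nilpotent operator $B$, we obtain for $|u|=\rho$ and $j\geq0$
\begin{equation}\label{powers}
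\norm{(u-B)^j|_{\cY}}\leq\omega^{-5J}(2\rho)^j,\qquad \norm{(u-B)^{-j}|_{\cY}}\leq\omega^{-5J}(2/\rho)^j .
\end{equation}
The same holds for $B^*$ on $\cX$, with the Hilbert norm or with $\norm\cdot_{\bg}$.

By Lemma \ref{chain} and (3), there are vectors $\mu_0,\dots,\mu_d$ satisfying \eqref{eqchain} for $E_0$, and an index $i_0\leq n$, such that
\begin{equation}\label{coef}
|\ip{\mu_{i_0}\otimes\nu}\eta|\geq\omega^n\delta/(n+1)\geq\omega^{2J}.
\end{equation}
In the same way there are $\lambda_0,\dots,\lambda_d$ satisfying \eqref{eqchain} for $E_0^*$, and $j_0\leq n$, with $|\ip\xi{\lambda_{j_0}\otimes\chi}|\geq\omega^{2J}$. Define
$$Y(u)=\sum_{i=0}^d\mu_i\otimes(u-B)^i,\qquad X(u)=\sum_{j=0}^d\lambda_j^*\otimes(u-B)^j .$$
Thus $Y(u)$ maps $\cH'$ into $\cH_{I_0}\otimes\cH'$, and $X(u)$ acts in the opposite direction. By \eqref{powers}, for $|u|=\rho$,
\begin{equation}\label{XY}
\norm{Y(u)\Pi_{\cY}},\ \norm{\Pi_{\cX}X(u)}\leq\omega^{-5J}\sum_{i\geq0}(2\omega^2)^i\leq\omega^{-6J}.
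\end{equation}

\emph{Step 2: the choice of $u$ and $K$.} The mean value of $u(u-B)^{l}$ over the circle $|u|=\rho$ is the identity for $l=-1$, and zero for every other integer $l$. Hence $\mu_{i_0}\otimes\nu$ is the mean value of $u\,Y(u)(u-B)^{-i_0-1}\nu$. By \eqref{coef} there is a point $u_0$ on the circle for which the vector
$$\nu'=\omega^{9J}u_0(u_0-B)^{-i_0-1}\nu\in\cY$$
satisfies $|\ip{Y(u_0)\nu'}\eta|\geq\omega^{11J}$. By \eqref{powers},
$$\norm{\nu'}_{\bh}\leq\omega^{4J}\,2^{i_0+1}\omega^{-3i_0}\leq 2^{J+1}\omega^J\leq1.$$
So $\psi(u)=\ip{Y(u)\nu'}\eta$ is a polynomial of degree at most $d$ whose maximum modulus on the circle is at least $\omega^{11J}$. The same argument, applied to $X(u)^*$, gives $\chi'\in\cX$ with $\norm{\chi'}_{\bg}\leq1$ such that the polynomial $\varphi(u)=\ip{X(u)\xi}{\chi'}$ has these properties too.

The maximum modulus on a circle of a polynomial of degree at most $d$ is at most $2^d$ times the geometric mean of its modulus. This classical inequality of Mahler follows by applying Jensen's formula to each linear factor. Geometric means are multiplicative, so we can fix $u$ with $|u|=\rho$ and
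$$|\varphi(u)\psi(u)|\geq4^{-d}\omega^{22J}\geq\omega^{23J}.$$
By \eqref{XY}, the vectors $\xi'=\omega^{6J}\Pi_{\cX}X(u)\xi$ and $\eta'=\omega^{6J}\Pi_{\cY}Y(u)^*\eta$ lie in the unit ball. Pairing them with $\chi'$ and $\nu'$ shows that $[\xi']_{\bg}[\eta']_{\bh}\geq\omega^{35J}$.

Let $K$ be the operator that Proposition \ref{tail} gives for $\xi'$, $\eta'$ and $m=35J$. Then $r=R+70J$, so $d=2r+34J$. The operator $S_0=Y(u)KX(u)$ satisfies
\begin{equation}\label{S0}
\norm{S_0}\leq\omega^{-12J},\qquad |\ip{S_0\xi}\eta|=\omega^{-12J}|\ip{K\xi'}{\eta'}|\geq\tfrac12\,\omega^{23J}.
\end{equation}

\emph{Step 3: exact commutation.} Let $\Lambda$ denote left multiplication by $u-B$. It commutes with $\Delta$, and $\Lambda+\Delta$ is right multiplication by $u-B$. Therefore
$$S_0=\sum_{i,j=0}^d\mu_i\lambda_j^*\otimes\Lambda^i(\Lambda+\Delta)^jK .$$
We discard the powers of $\Lambda$ above $34J$. That is, for all $i,j\geq0$ we put
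$$C_{i,j}=\sum_{\substack{0\leq l\leq j\\ i+j-l\leq34J}}\binom jl\Lambda^{i+j-l}\Delta^lK,\qquad S_1=\sum_{i,j=0}^d\mu_i\lambda_j^*\otimes C_{i,j}.$$
Pascal's rule gives $C_{i,j+1}=C_{i+1,j}+\Delta C_{i,j}$. If $i+j>d$, then every term of $C_{i,j}$ has $l>2r$, so $C_{i,j}=0$. We also have
$$[E_0,\mu_i\lambda_j^*]=\mu_{i-1}\lambda_j^*-\mu_i\lambda_{j-1}^*,$$
where $\mu_{-1}=\lambda_{-1}=0$. Hence
$$[A_L,S_1]=\sum_{i,j=0}^d\mu_i\lambda_j^*\otimes\big(C_{i+1,j}-C_{i,j+1}+\Delta C_{i,j}\big)=0 .$$

It remains to compare $S_1$ with $S_0$. Write $\Delta=(\Lambda+\Delta)-\Lambda$ and recall that $K=\Pi_{\cY}K\Pi_{\cX}$. Then \eqref{powers} gives $\norm{\Lambda^{i+j-l}\Delta^lK}\leq2^l\omega^{-10J}(2\rho)^{i+j}$. Consequently
$$\norm{C_{i,j}-\Lambda^i(\Lambda+\Delta)^jK}\leq\omega^{-10J}(6\rho)^{i+j},$$
and the left side vanishes when $i+j\leq34J$. Since $\norm{\mu_i\lambda_j^*}\leq\omega^{-i-j}$ and $12\omega\leq\frac12$,
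$$\norm{S_1-S_0}\leq\omega^{-10J}\sum_{t>34J}(t+1)(6\omega^2)^t\leq\omega^{-10J}\sum_{t>34J}(\omega/2)^t\leq\omega^{24J}.$$
With \eqref{S0} we get $\norm{S_1}\leq2\omega^{-12J}$ and $|\ip{S_1\xi}\eta|\geq\frac14\omega^{23J}$. Take $S=\frac12\omega^{12J}S_1$.
\end{proof}

\section{A Coupling of Two Random Words}

In this section we find words that fit the hypotheses of Proposition \ref{key} inside any two subsets of $\Omega$ of positive measure. Fix an integer $q\geq4$. For $n\geq1$ put
\begin{equation}\label{blocks}
t_b=n^2(b+1)^q,\qquad I_0=\{1,\dots,t_0\},\qquad I_b=\{t_{b-1}+1,\dots,t_b\}\quad(b\geq1).
\end{equation}
Then $|I_b|=n^2s_b^2$, where $s_b=((b+1)^q-b^q)^{1/2}$. For $x\in\Omega$ we write $h_b(x)=\sum_{j\in I_b}x_j$.

\begin{prop}\label{coupling}
Let $G,G'\subseteq\Omega$ have positive measure and let $\delta>0$. There are positive integers $r_0,\kappa_1,\kappa_2,\dots$ with the following property. Put $J_b=n\kappa_b$, $R=nr_0$ and $d=2R+174J_1$. For every sufficiently large $n$ there are $x\in G$ and $y\in G'$ such that
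\begin{enumerate}
\item $h_0(y)\geq d$ and $h_0(x)\leq-d$;
\item $R+\sum_{a\prec b}(h_a(y)-h_a(x))\geq2J_b$ for all $b\geq1$;
\item both of the following sums are at most $\delta^2$:
\begin{gather*}
\dist(e_{y|I_0},\ker E_0^{\,n+1})^2+\sum_{b\geq1}\dist(e_{y|I_b},\cY_{I_b}(J_b))^2,\\
\dist(e_{x|I_0},\ker (E_0^*)^{n+1})^2+\sum_{b\geq1}\dist(e_{x|I_b},\cX_{I_b}(J_b))^2 .
\end{gather*}
\end{enumerate}
\end{prop}

\begin{proof}
We first choose the constants. None of them depends on $n$. Let $\theta=\mathbf m(G)\,\mathbf m(G')$. Take $C>0$ such that
$$\sum_{b\geq1}4\exp(-C^2\sqrt b/16)\leq\theta\delta^2/20,$$
and put $\kappa_b=\lceil Cs_bb^{1/4}\rceil$ and $\sigma_b=\sum_{a\prec b}s_aa^{-2/3}$. Since $s_b$ is comparable to $b^{(q-1)/2}$, the number $\sigma_b$ is comparable to $s_bb^{1/3}$ for $b\geq3$. Hence $\sum_{b\geq3}\sigma_b^{-1}<\infty$, and there is a positive integer $r_0$ with $r_0+\sigma_b\geq2\kappa_b$ for all $b\geq1$. Finally take $D\geq2(2r_0+174\kappa_1)$ so large that
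$$4/D^2\leq\theta/20,\qquad \exp(-D/2)\leq\theta\delta^2/20 .$$

Let $n>D$. Put $\beta_j=D/n$ for $j\in I_0$, and $\beta_j=b^{-2/3}/(ns_b)$ for $j\in I_b$ with $b\geq1$. We choose the pairs $(x_j,y_j)$ independently for different $j$. For $j\in I_0$, the signs $x_j$ and $y_j$ are independent, with means $-\beta_j$ and $\beta_j$. For $j\notin I_0$, the pair equals $(-1,1)$ with probability $\beta_j$, and it equals each of $(1,1)$ and $(-1,-1)$ with probability $(1-\beta_j)/2$. Thus $y$ and $-x$ have the same law, namely the product measure with means $\beta_j$.

The likelihood ratios $\prod_{j\leq L}(1+\beta_jy_j)$ form a martingale under $\mathbf m$. Their second moments are at most
$$\prod_j(1+\beta_j^2)\leq\exp\Big(D^2+\sum_{b\geq1}b^{-4/3}\Big).$$
So the laws of $x$ and $y$ have densities that are bounded in $L^2(\mathbf m)$, uniformly in $n$. For cylinder sets $Z$ and $Z'$, the probability $\mathbb P(x\in Z,\,y\in Z')$ tends to $\mathbf m(Z)\mathbf m(Z')$ as $n\to\infty$, because the coordinates involved eventually lie in $I_0$. Approximating $G$ and $G'$ by cylinder sets and using the $L^2$ bound, we get
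\begin{equation}\label{limit}
\lim_{n\to\infty}\mathbb P(x\in G,\ y\in G')=\theta .
\end{equation}

The variable $h_0(y)$ has mean $Dn$ and variance at most $n^2$. Hence the event $\{h_0(y)\geq Dn/2\}$ fails with probability at most $4/D^2\leq\theta/20$. On this event $h_0(y)\geq d$. Conditionally on $h_0(y)$, the word $y|I_0$ is uniform among the words of that weight. So, by Lemma \ref{dim}(2), the integral over this event of the first term in (3) is at most $\exp(-D/2)$.

For $b\geq1$, the density of $y|I_b$ has second moment at most $e$. By the Cauchy--Schwarz inequality and Lemma \ref{dim}(1),
$$\mathbb E\,\dist(e_{y|I_b},\cY_{I_b}(J_b))^2\leq4\exp(-C^2\sqrt b/16).$$
Markov's inequality now shows that the conditions on $y$ in (1) and (3) hold outside an event of probability at most $\theta/20+\theta/10$. The same is true for $x$.

For $b\geq3$, the variable $W_b=\sum_{a\prec b}(h_a(y)-h_a(x))$ is a sum of independent variables with values in $\{0,2\}$. Its mean is $2n\sigma_b$ and its variance is at most $4n\sigma_b$. For $b=1,2$ we have $W_b=\sigma_b=0$. By Chebyshev's inequality,
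$$\mathbb P(W_b<n\sigma_b\text{ for some }b)\leq\frac4n\sum_{b\geq3}\sigma_b^{-1}.$$
Outside this event (2) holds, by the choice of $r_0$. Altogether, the probability that one of (1), (2), (3) fails is at most $3\theta/10+O(1/n)$. Comparing with \eqref{limit} finishes the proof.
\end{proof}

\section{Hyperinvariant Subspaces}

The decay of the coefficients is used only in the following Lemma.

\begin{lem}\label{scales}
Assume \eqref{reg} and $\sum_j|c_j|\leq\frac12$. Fix an integer $q\geq\max\{4,4/\varepsilon\}$, take the blocks \eqref{blocks}, and put $\omega=\exp(-2\gamma_{n^2})$. If $n$ is large enough, then $\omega\leq\frac1{24}$ and \eqref{standing} holds for every $k$.
\end{lem}

\begin{proof}
Put $\zeta=\exp(-\gamma_{t_0})$, so that $\omega=\zeta^2$ and $\zeta\leq\exp(-\gamma_1n^{2\varepsilon})$. For large $n$ we have $\zeta\leq\frac15$ and
$$(t_b+1)^{M+1}\leq(t_1+1)^{b(M+1)}\leq\zeta^{-b}\qquad(b\geq1).$$
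The sequence $\gamma_j$ is increasing, so $\norm{F_0}\leq(t_0+1)^{M+1}\zeta^{-1}\leq\omega^{-1}$.

Since $q\varepsilon\geq4$, the quotient $\gamma_{t_b}/(b+1)^4$ is non-decreasing in $b$. Hence, for $b\geq1$,
$$\gamma_{t_{b-1}}\geq b^4\gamma_{t_0},\qquad \gamma_{t_b}-\gamma_{t_{b-1}}\geq((b+1)^4-b^4)\gamma_{t_0}\geq15b\,\gamma_{t_0}.$$
By \eqref{reg}, $\norm{E_b}\leq\zeta^{-b}\exp(-\gamma_{t_{b-1}})$. For $b\geq3$ we also have $\sum_{a\prec b}\norm{F_a}\leq\zeta^{-b}\exp(\gamma_{t_{b-2}})$. Therefore
\begin{gather*}
\sum_{b\geq2}\norm{E_b}\leq\sum_{b\geq2}\zeta^{\,b^4-b}\leq2\zeta^{14}\leq\omega^5,\\
\sum_b\sum_{a\prec b}\norm{F_a}\norm{E_b}\leq\sum_{b\geq3}\zeta^{\,15(b-1)-2b}\leq2\zeta^{24}\leq\omega^3 .
\end{gather*}
The bounds on $E_0$ and $E_1$ follow from the normalization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Multiplying $A$ by a non-zero scalar leaves $\cC$ unchanged and preserves \eqref{reg}, with a larger $M$. So we may assume that $\sum_j|c_j|\leq\frac12$. Fix $q$ as in Lemma \ref{scales}. Suppose that $p\in\cR$ is a $\cC$-invariant projection with $0<\tau(p)<1$.

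Let $p_L$ be the trace preserving conditional expectation of $p$ onto $\cM_L$. Write $\cR=\cM_L\otimes\cR_L$ and let it act on $\cH_{\{1,\dots,L\}}\otimes L^2(\cR_L)$. Denote by $\hat1$ the trace vector of $\cR_L$. For $x\in\Omega$ we write $e_x$ for the basis vector given by the first $L$ letters of $x$. Define
$$\phi_L(x)=\ip{p_Le_x}{e_x},\qquad \epsilon_L(x)=\norm{(p-p_L)(e_x\otimes\hat1)}.$$
If $S\in\cC_L$, then $(1-p)Sp=0$. Hence
\begin{align*}
\ip{Sp_Le_x}{(1-p_L)e_y}&=\ip{(1-p)Sp_L(e_x\otimes\hat1)}{e_y\otimes\hat1}\\
&=\ip{(1-p)S(p_L-p)(e_x\otimes\hat1)}{e_y\otimes\hat1},
\end{align*}
and so
\begin{equation}\label{upper}
|\ip{Sp_Le_x}{(1-p_L)e_y}|\leq\norm S\,\epsilon_L(x)\qquad(x,y\in\Omega).
\end{equation}

We have $\int\epsilon_L^2\,d\mathbf m=\norm{p-p_L}_2^2\to0$. By Fatou's lemma, almost every $x$ satisfies
\begin{equation}\label{liminf}
\liminf_{k\to\infty}\ \epsilon_{n^2(k+1)^q}(x)=0\qquad\text{for every }n\geq1 .
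\end{equation}
The functions $\phi_L$ form a martingale with values in $[0,1]$ and mean $\tau(p)$. So they converge almost everywhere to a function with mean $\tau(p)$. Thus there are $\delta>0$ and sets $G,G'$ of positive measure such that $\lim_L\phi_L>2\delta$ on $G$ and $\lim_L\phi_L<1-2\delta$ on $G'$. We may assume that \eqref{liminf} holds everywhere on $G$.

Apply Proposition \ref{coupling} to $G$, $G'$ and $\delta$, and let $\omega$ be as in Lemma \ref{scales}. The quotient $d/J_1$ does not depend on $n$. Moreover $J_1\geq n$, and $\omega\to0$ as $n\to\infty$. Hence \eqref{small} holds for large $n$. Fix such an $n$, large enough also for Lemma \ref{scales} and Proposition \ref{coupling}. Fix the words $x\in G$ and $y\in G'$ given by that Proposition.

Now let $L=t_k$, with $k\geq2$ so large that $\phi_L(x)\geq2\delta$ and $1-\phi_L(y)\geq2\delta$. Put
$$\xi=p_Le_x,\qquad\eta=(1-p_L)e_y,\qquad \bg=(h_b(x))_{b=1}^k,\qquad\bh=(h_b(y))_{b=1}^k .$$
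Let $\mu$ and $\nu$ be the orthogonal projections of the two tensor factors of $e_y\in\cH_{I_0}\otimes\cH'$ onto $\ker E_0^{\,n+1}$ and $\cY$. Let $\lambda$ and $\chi$ be the projections of the factors of $e_x$ onto $\ker(E_0^*)^{n+1}$ and $\cX$. These four subspaces are invariant under the relevant selfadjoint operators $H_b$, so the projections preserve weights. Conditions (1) and (2) of Proposition \ref{key} therefore follow from (1) and (2) of Proposition \ref{coupling}.

By part (3) of Proposition \ref{coupling}, $\norm{e_y-\mu\otimes\nu}\leq\delta$ and $\norm{e_x-\lambda\otimes\chi}\leq\delta$. Since $\ip\xi{e_x}\geq2\delta$ and $\ip{e_y}\eta\geq2\delta$, condition (3) of Proposition \ref{key} holds as well. That Proposition and \eqref{upper} give
$$\epsilon_{t_k}(x)\geq\omega^{36J_1}\qquad\text{for all large }k .$$
The right side is positive and does not depend on $k$, which contradicts \eqref{liminf}.

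Finally, the projection onto a hyperinvariant subspace of $A$ belongs to $\cR$ and is invariant under $\cC$. So it is $0$ or $1$.
\end{proof}

Together with the results of \cite{Tuc} recalled in the introduction, this answers Tucci's question.

\begin{cor}
For every $0<\alpha<1$, the operator $\sum_{j\geq1}\alpha^jV_j$ is a quasinilpotent generator of $\cR$ with no non-trivial hyperinvariant subspace.
\end{cor}

\begin{obs}\label{nest}
The operator $A$ has a continuous nest of invariant projections in $\cR$. Indeed, $T=\sum_j2^{-j}Q_j$ is uniformly distributed on $[0,1]$, and $TV_j=V_j(T-2^{-j})$. So the spectral projection $1_{[0,t]}(T)$, which has trace $t$, is invariant under every $V_j$.
\end{obs}

An algebra of operators is transitive if it has no non-trivial closed invariant subspace. Transitive algebras that are not weakly dense were first obtained in \cite{O2,O1}. Theorem \ref{main} shows that such an algebra can be locally finite dimensional.

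\begin{cor}
There are finite dimensional unital algebras $\mathcal A_1\subseteq\mathcal A_2\subseteq\cdots$ of operators on $L^2(\cR)$ whose union is transitive and is not dense in $\mathcal B(L^2(\cR))$ for the weak operator topology.
\end{cor}

\begin{proof}
Take $c_j=2^{-j}$. Let $\mathcal A_L$ be generated by the left multiplications by $\cC_L$ and the right multiplications by $\cM_L$. These are two commuting finite dimensional algebras, so $\mathcal A_L$ is finite dimensional. The projection onto a common invariant subspace of the $\mathcal A_L$ commutes with the right action of $\cR$, and hence belongs to $\cR$. It is trivial by Theorem \ref{main}. The weak closure of the union commutes with the non-scalar operator $A$, so it is a proper subalgebra.
\end{proof}

Without any assumption on the rate of decay we can prove the following. It extends the results of \cite{Tuc} on finite tensor products, and it covers the whole diagonal masa $\{P_j:j\geq1\}''$.

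\begin{prop}
Let $\{c_j\}_j\in l_1(\N)$ with $c_j\neq0$ for all $j$. If a $\cC$-invariant projection $p\in\cR$ commutes with $P_i$ for some $i$, then $p$ is $0$ or $1$.
\end{prop}

\begin{proof}
For $j\neq i$ put
$$\Sigma_j=P_iP_j+Q_iQ_j+\frac{c_i}{c_j}V_iV_j^*+\frac{c_j}{c_i}V_i^*V_j .$$
The operators $1-\Sigma_j$ already appear in \cite{Tuc}. The element $\Sigma_j$ is the flip of the factors $i$ and $j$, conjugated by $(c_iP_i+Q_i)(c_jP_j+Q_j)$. Hence $\Sigma_j^2=1$, and conjugation by $\Sigma_j$ exchanges $P_i$ with $P_j$, $c_iV_i$ with $c_jV_j$, and $c_i^{-1}V_i^*$ with $c_j^{-1}V_j^*$. In particular $\Sigma_j\in\cC$, and $\Sigma_j$ maps the range of $p\wedge P_i$ onto the range of $p\wedge P_j$. Therefore
$$\tau(p\wedge P_i)=\tau(p\wedge P_j)\leq\tau(pP_j).$$
The right side tends to $\tau(p)/2$ as $j\to\infty$.

Separate the $i$-th tensor factor and write $p=P_i\otimes p'+Q_i\otimes p''$. The last inequality gives $\tau(p')\leq\tau(p'')$. Invariance under $V_i\in\cC$ gives $p''\leq p'$. Hence $p'=p''$, and $p$ commutes with $V_i^*$. Conjugating by $\Sigma_j$, we see that $p$ is invariant under every $V_j^*$. It is also invariant under every $V_j$, so it lies in the center of $\cR$.
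\end{proof}

\begin{question}
Does Theorem \ref{main} hold for every summable sequence of non-zero numbers? In particular, does it hold for $c_j=1/j^2$?
\end{question}

\end{document}
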